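\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{smpl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\pat}{\mathbf{p}}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Pattern algebras and edge reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pattern algebra of a family of combinatorial objects is spanned by the functions that count substructures. Penaguiao showed that it is free whenever the objects carry a commutative product, extending a theorem of Whitney on graphs. We use the structure behind this result to study when an object is determined by its smaller patterns. We prove that if a linear combination of $s$ objects is annihilated by all smaller pattern functions, then its objects of least weight have at most $s^2$ divisors.

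Our main application is to Harary's edge reconstruction conjecture. We prove the conjecture for every graph with $n$ vertices and at least $100n$ edges. M\"uller's theorem of 1977 requires about $n\log_2 n$ edges.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Counting the small substructures of an object is a basic way of describing it. These counts are not independent, because a product of two of them is a linear combination of others. They therefore span an algebra. For graphs, Whitney \cite{Whi32} found all the relations in this algebra.

Penaguiao \cite{Pen20} constructed such a \emph{pattern algebra} for every combinatorial presheaf, that is, for every species with restrictions in the sense of \cite{AM10}. He proved that it is free for commutative presheaves and for marked permutations. Later work gave antipode formulas \cite{PV22} and the dimension of the region of feasible densities of permutation patterns \cite{GKMP23}.

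Freeness describes the relations that pattern counts satisfy on all objects. In this paper we study the complementary question: when do the counts of smaller patterns determine an object? For graphs this is the reconstruction problem, to which Tutte \cite{Tut79} and Kocay \cite{Koc82} applied the algebra of subgraph counts. We show that the triangularity underlying the freeness theorem gives a general obstruction to the failure of reconstruction. We then use it to prove the edge reconstruction conjecture for all graphs of average degree at least $200$.

\subsection{Edge reconstruction}

Graphs are finite and simple unless stated otherwise. The \emph{edge deck} of a graph $G$ is the multiset of isomorphism types of the graphs obtained from $G$ by deleting one edge. We call $G$ \emph{edge-reconstructible} if every graph with the same edge deck is isomorphic to $G$. Harary \cite{Har64} conjectured that every graph with at least four edges is edge-reconstructible.

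Suppose that $G$ has $n$ vertices and $m$ edges. Lov\'asz \cite{Lov72} proved the conjecture when $m>\frac12\binom n2$. M\"uller \cite{Mul77} proved it when $2^{m-1}>n!$, which requires $(1+o(1))\,n\log_2 n$ edges. To our knowledge, the order of this bound has not been improved. Better bounds are known under further hypotheses. For instance, Caunter and Nash-Williams showed that an average degree logarithmic in the maximum degree suffices, and Pyber \cite{Pyb90} settled the case of large Hamiltonian graphs. We refer to the survey \cite{Bon91} for these results.

Our main result removes the logarithm with no further hypothesis.

\begin{thm}[Linearly many edges suffice]\label{thm:main}
Every graph with $n\geq1$ vertices and at least $100n$ edges is edge-reconstructible.
\end{thm}

We have not optimized the constant, and we do not settle the conjecture for sparser graphs.

\subsection{Null combinations in commutative presheaves}

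The new algebraic ingredient holds in every connected commutative presheaf $h$. We write $\mathcal G(h)$ for its monoid of objects up to isomorphism, and $\pat_a(x)$ for the number of occurrences of the pattern $a$ in $x$. These notions, and that of a shuffle, are recalled in Section~\ref{sec:prel}.

\begin{defin}[Null combinations and weights]
Let $\nu=\sum_x\nu_x\,x$ be a rational linear combination of objects of size $m$. For a function $F$ on $\mathcal G(h)$, put $\nu(F)=\sum_x\nu_xF(x)$. We say that $\nu$ is \emph{null} if $\nu(\pat_a)=0$ for every object $a$ of size less than $m$.

A \emph{weight} is a function $w:\mathcal G(h)\to\mathbb R$ such that $w(a\cdot b)=w(a)+w(b)$, and $w(c)<w(a)+w(b)$ for every shuffle $c\neq a\cdot b$ of $a$ and $b$.
\end{defin}

The difference of two graphs with the same edge deck is a null combination. Weights always exist: the proof of freeness in \cite[Theorem 4.8]{Pen20} shows that the number of irreducible factors is one.

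\begin{thm}[Divisor bound]\label{thm:div}
Let $h$ be a connected commutative presheaf with a weight $w$, and let $\nu$ be a null combination. Let $x$ have least weight in the support of $\nu$, and suppose that $x=r\cdot y$. If $s$ objects in the support of $\nu$ contain the pattern $r$, then $y$ has at most $s^2$ divisors in $\mathcal G(h)$.
\end{thm}

For subsets of a fixed set, lower bounds on the support of a null combination are classical \cite{FP83}, and they are closely related to the general form of M\"uller's theorem in \cite{ACKR89}. Theorem~\ref{thm:div} allows us to label only a few vertices of a graph, so that we no longer pay for all $n!$ labelings. Its proof adapts the method of partial derivatives \cite{NW97}; similar rank estimates for sparse polynomials appear in \cite{For15,GKPT17}. It also has a consequence for vertex reconstruction, given in Corollary~\ref{cor:vertex}.

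\section{Notation and preliminaries}\label{sec:prel}

All logarithms are to base $2$.

\subsection{Presheaves and pattern functions}

A \emph{presheaf} $h$ assigns to each finite set $I$ a finite set $h[I]$ of objects of size $|I|$, with functorial relabelings and restrictions $x\mapsto x|_J$ for $J\subseteq I$. It is \emph{connected} if $|h[\emptyset]|=1$. It is \emph{commutative} if it has a unital, associative and commutative product $h[I]\times h[J]\to h[I\sqcup J]$ compatible with relabelings and restrictions. The isomorphism classes of objects then form a commutative monoid $(\mathcal G(h),\cdot)$.

For $x\in h[I]$, let $\pat_a(x)$ be the number of sets $J\subseteq I$ with $x|_J\cong a$. We say that $x$ \emph{contains} $a$ if $\pat_a(x)>0$. For $c\in h[I]$, let $\binom{c}{a,b}$ count the pairs $(J,J')$ with $J\cup J'=I$, $c|_J\cong a$ and $c|_{J'}\cong b$. We call $c$ a \emph{shuffle} of $a$ and $b$ if $\binom c{a,b}>0$ and $|c|=|a|+|b|$.

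We use three facts about connected commutative presheaves, which are Theorem~1.3, Remark~2.5 and Corollary~4.7 of \cite{Pen20}. First,
\begin{equation}\label{eq:prod}
\pat_a\pat_b=\sum_c\binom{c}{a,b}\pat_c\,.
\end{equation}
Second, $a\cdot b$ is a shuffle of $a$ and $b$. Third, every element of $\mathcal G(h)$ factors uniquely into irreducibles, up to the order of the factors. In particular, the quotient $x/b$ is well defined when $b$ divides $x$.

\subsection{Marked graphs}

Fix a finite set $U$. A \emph{$U$-marked graph} is a graph whose vertex set contains $U$, and isomorphisms of marked graphs fix $U$ pointwise. The \emph{joint union} of two marked graphs is obtained by gluing them along $U$. The case $|U|=1$ is studied in \cite[Section 4.3]{Pen20}. An injection $\iota:U\to V(X)$ turns a graph $X$ into a marked graph $(X,\iota)$.

\begin{smpl}[The edge presheaf]\label{ex:edge}
Let $\mathtt E_U[I]$ be the set of loopless $U$-marked multigraphs with edge set $I$ and no isolated unmarked vertex, up to renaming of the unmarked vertices. To restrict, delete edges and then delete the isolated unmarked vertices. With the joint union, $\mathtt E_U$ is a connected commutative presheaf. The irreducible factors of a marked graph $X$ are its edges inside $U$ and the components of $X-U$, each taken with its edges to $U$.

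The number of unmarked vertices is a weight. Indeed, in a shuffle of $a$ and $b$ other than $a\cdot b$, the copies of $a$ and $b$ share an unmarked vertex.
\end{smpl}

We call two components of $X-U$ \emph{equivalent} if the corresponding irreducible factors are isomorphic. That is, some isomorphism between the components preserves the neighborhood in $U$ of every vertex.

\subsection{Graphs with the same edge deck}

An \emph{embedding} of a graph $A$ in a graph $X$ is an injection $V(A)\to V(X)$ that sends edges to edges. We write $\emb(A,X)$ for the number of embeddings.

Suppose that $G$ and $H$ are non-isomorphic graphs with the same edge deck, with $n$ vertices and $m\geq100n$ edges. Summing $\emb(A,X-f)$ over the edges $f$ of $X\in\{G,H\}$ gives $(m-|E(A)|)\emb(A,X)$. This yields the edge version of Kelly's lemma \cite{Kel57}:
\begin{equation}\label{eq:kelly}
\emb(A,G)=\emb(A,H)\qquad\text{whenever }|E(A)|<m\,.
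\end{equation}
Applied to the stars with fewer than $n$ edges, it shows that $G$ and $H$ have the same degree sequence. We may therefore delete the isolated vertices from both graphs. This preserves \eqref{eq:kelly} for graphs $A$ without isolated vertices, and hence for all $A$.

\begin{defin}[Bad pairs]
A \emph{bad pair} consists of non-isomorphic graphs $G,H$ without isolated vertices, both with $n$ vertices and $m\geq100n$ edges, that satisfy \eqref{eq:kelly}.
\end{defin}

To prove Theorem~\ref{thm:main}, we must show that there is no bad pair. The following lemma is Nash-Williams's form \cite{Nas78} of the argument of Lov\'asz and M\"uller.

\begin{lm}[Counting lemma]\label{lm:count}
If $(G,H)$ is a bad pair and $T\neq G$ is a spanning subgraph of $G$, then
$$\emb(T,G)\geq 2^{m-|E(T)|-1}\,|\Aut(G)|\,.$$
\end{lm}

\begin{proof}
Identify subsets of $E(G)$ with spanning subgraphs. For $A\subseteq E(G)$, let $N_X(A)$ count the bijections $V(G)\to V(X)$ under which the edges of $G$ sent to edges of $X$ are exactly those of $A$. Then $\emb(A,X)=\sum_{A'\supseteq A}N_X(A')$. Since $\emb(G,H)=0$, inclusion--exclusion and \eqref{eq:kelly} give
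$$N_G(A)-N_H(A)=(-1)^{m-|A|}\,|\Aut(G)|\,.$$
Thus $N_G(A)\geq|\Aut(G)|$ whenever $m-|A|$ is even. Now sum over all such $A\supseteq E(T)$.
\end{proof}

We also need a standard fact on automorphisms, familiar from \cite{Luk82}.

\begin{lm}[Stabilizer lemma]\label{lm:stab}
Let $S$ be a connected graph, and let $\Gamma_0$ be a group of automorphisms of $S$ that fixes a vertex. Then $|\Gamma_0|$ divides $\prod_{x\in V(S)}\deg_S(x)!$.
\end{lm}

\begin{proof}
List the vertices as $x_1,x_2,\dots$, so that $\Gamma_0$ fixes $x_1$ and every later vertex has an earlier neighbor. Let $\Gamma_j\leq\Gamma_0$ be the subgroup fixing every neighbor of $x_1,\dots,x_j$. As $\Gamma_{j-1}$ fixes $x_j$, it acts on the neighbors of $x_j$, with kernel $\Gamma_j$. Hence $[\Gamma_{j-1}:\Gamma_j]$ divides $\deg_S(x_j)!$. The last group in the chain is trivial.
\end{proof}

\subsection{Strategy for establishing reconstructibility}

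As in \cite{Pyb90}, we apply Lemma~\ref{lm:count} to a spanning tree $T$. A connected graph has at most $\prod_v\deg(v)\leq(2m/n)^n$ spanning trees, so
\begin{equation}\label{eq:trees}
\emb(T,G)\leq(2m/n)^n\,|\Aut(T)|\,.
\end{equation}
It therefore suffices to find a spanning tree that is not much more symmetric than $G$. A general graph has no such tree.

\begin{rem}[The limit of counting]
Let $Q$ be the incidence graph between the elements of $\{1,\dots,d\}$ and all its subsets. It has $n=2^d+d$ vertices and about $\frac12n\log n$ edges. Exchanging subsets that differ only in the element $i$, for $i=1,\dots,d$ in turn, we can send any prescribed set of edges to non-edges while sending all other edges to edges. So $Q$ satisfies the conclusion of Lemma~\ref{lm:count} for every $T$, and that lemma alone cannot improve the order of M\"uller's bound.
\end{rem}

The obstacle is that few vertices of high degree may carry many inequivalent components. Theorem~\ref{thm:div} rules this out in a bad pair, provided that the vertices of high degree have few possible placements. The number of placements is in turn controlled by the number of inequivalent components. We combine these two estimates over all degree thresholds.

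\section{Null combinations in commutative presheaves}

In this section we prove the divisor bound and apply it to marked graphs.

\subsection{Proof of the divisor bound}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
Let $m=|x|$, and let $D$ be the set of divisors of $y$. Consider the matrix
$$M(a,b)=\nu(\pat_a\pat_{x/b})=\sum_z\nu_z\,\pat_a(z)\,\pat_{x/b}(z)\,,\qquad a,b\in D\,.$$
The object $x/b=r\cdot(y/b)$ contains $r$. So only the $s$ objects $z$ in the support that contain $r$ contribute to this sum, and $M$ has rank at most $s$.

We now expand $M(a,b)$ by \eqref{eq:prod}. Recall that $\nu(\pat_c)=0$ if $|c|<m$, and note that $\nu(\pat_c)=\nu_c$ if $|c|=m$. It follows that $M(a,b)=0$ when $|a|<|b|$.

Suppose that $|a|=|b|$ and $w(a)\leq w(b)$. Then only the shuffles of $a$ and $x/b$ contribute. Those other than $a\cdot(x/b)$ have weight less than $w(x)$, so they are not in the support of $\nu$. Hence
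\begin{equation}\label{eq:entry}
M(a,b)=\binom{a\cdot(x/b)}{a,\;x/b}\,\nu_{a\cdot(x/b)}\,,
\end{equation}
where the first factor is positive. This vanishes if $w(a)<w(b)$. Therefore $M$ is block triangular when the divisors are grouped by size and weight, in lexicographic order.

Consider a diagonal block with $k$ rows. By \eqref{eq:entry}, its diagonal entries are nonzero. For fixed $b$, the objects $a\cdot(x/b)$ are distinct by unique factorization, and they all contain $r$. So each column of the block has at most $s$ nonzero entries. A set of columns that spans the column space has a nonzero entry in every row, so the block has rank at least $k/s$.

The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks. We conclude that $s\geq|D|/s$.
\end{proof}

\subsection{Marked graphs}

Let $(G,H)$ be a bad pair, let $U\subseteq V(G)$, and let $R$ be obtained from $G$ by deleting some components of $G-U$. We write $s(R,U)$ for the number of isomorphism types of marked graphs $(X,\varphi|_U)$, where $X\in\{G,H\}$ and $\varphi$ is an embedding of $R$ in $X$.

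\begin{cor}\label{cor:edge}
If the deleted components form equivalence classes of sizes $k_1,\dots,k_t$, then
$$\prod_{\ell=1}^t(k_\ell+1)\leq s(R,U)^2\,.$$
Moreover, $G$ is connected.
\end{cor}

\begin{proof}
In the presheaf $\mathtt E_U$, let
$$\nu=\sum_{\iota:U\hookrightarrow V(G)}(G,\iota)\;-\sum_{\iota:U\hookrightarrow V(H)}(H,\iota)\,.$$
No terms cancel, since $G\not\cong H$. If a marked graph $a$ is simple, then $\sum_\iota\pat_a(X,\iota)$ is the number of embeddings of its underlying graph in $X$, divided by the number of automorphisms of $a$. If $a$ has parallel edges, this sum is zero. So $\nu$ is null by \eqref{eq:kelly}.

Every object in the support has weight $n-|U|$, for the weight of Example~\ref{ex:edge}. Apply Theorem~\ref{thm:div} with $x=G$ and $r=R$. Exactly $s(R,U)$ objects in the support contain $r$, and $x/r$ has $\prod_\ell(k_\ell+1)$ divisors.

Connectedness is classical, and also follows by taking $U=\emptyset$ and $R$ empty. If $G=a\cdot b$ with $a,b$ nonempty, then $\nu(\pat_a\pat_b)=0$ by \eqref{eq:kelly}. But this is the diagonal entry $M(a,a)$, which is nonzero by \eqref{eq:entry}.
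\end{proof}

The same argument applies to vertex-deleted subgraphs. We record the result, although it is not needed later.

\begin{cor}\label{cor:vertex}
Let $G$ be a graph on $n\geq3$ vertices. Suppose that, for some $U\subseteq V(G)$, the components of $G-U$ form equivalence classes of sizes $k_1,\dots,k_t$ with $\prod_\ell(k_\ell+1)>4n^{2|U|}$. Then $G$ is determined by its multiset of vertex-deleted subgraphs.
\end{cor}

\begin{proof}
Consider the presheaf of graphs on $I\sqcup U$ that induce $G[U]$ on $U$, with induced subgraphs as restrictions and gluing along $G[U]$ as product. Minus the number of edges not inside $U$ is a weight. Suppose that $H\not\cong G$ has the same vertex-deleted subgraphs as $G$. By Kelly's lemma \cite{Kel57}, every graph on fewer than $n$ vertices has equally many induced copies in $G$ and $H$. Define $\nu$ as above, summing only over induced embeddings $\iota$ of $G[U]$. Then $\nu$ is null, and its support has at most $2n^{|U|}$ objects, all of the same weight. This contradicts Theorem~\ref{thm:div} with $r$ the unit.
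\end{proof}

\section{Edge reconstruction with linearly many edges}

In this section we prove Theorem~\ref{thm:main}. We fix a bad pair $(G,H)$ and write $V=V(G)$. By Corollary~\ref{cor:edge}, $G$ is connected. Degrees are taken in $G$ unless indicated, and
$$U_\Delta=\{v\in V:\deg v\geq\Delta\}\,.$$
We often use that $m/u\geq100$ whenever $1\leq u\leq n$.

Section~\ref{sec:tree} introduces a measure of the variety of components in $G$. In Section~\ref{sec:main} we state three lemmas about it and deduce the theorem. The lemmas are proved in Section~\ref{sec:proofs}.

\subsection{The elimination tree}\label{sec:tree}

Fix a linear order on $V$ along which the degrees do not decrease, and call the last vertex the \emph{root}. Let $C_v$ be the vertex set of the component of $v$ in the subgraph induced by $\{z:z\leq v\}$. If $v$ is not the root, its \emph{parent} $\pi(v)$ is the first vertex outside $C_v$ that has a neighbor in $C_v$. Note that $\pi(v)>v$. This defines the elimination tree of the order; see \cite{Liu90}. The following properties are immediate.
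\begin{itemize}
\item The sets $C_v$ with $\pi(v)=x$ are the components of the subgraph induced by $C_x\setminus\{x\}$. Each contains a neighbor of $x$, so $x$ has at most $\deg x$ children.
\item The vertices of $C_v$ have degree at most $\deg v$. Their neighbors outside $C_v$ have degree at least $\deg\pi(v)$.
\end{itemize}

\begin{defin}[Twins and ratios]
Two vertices $v,v'$ with the same parent are \emph{twins} if there is an isomorphism $\theta:G[C_v]\to G[C_{v'}]$ such that, for every $z\in C_v$, the neighbors of $z$ outside $C_v$ are exactly the neighbors of $\theta(z)$ outside $C_{v'}$. This is an equivalence relation. We write $\mu(v)$ for the size of the class of $v$, and define the \emph{ratio}
$$\rho(v)=\frac{\deg\pi(v)}{\mu(v)}\geq1\,.$$
The root has ratio $1$.
\end{defin}

Since $\theta$ preserves degrees in $G$, and $v$ has the largest degree in $C_v$, twins have the same degree.

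Let $N(t)$ be the number of vertices of ratio at least $t$. Let $\kappa$ be the least real number $\kappa\geq1$ such that
$$N(t)\leq\kappa\,m\,t^{-1/4}\qquad\text{for all }t\geq1\,.$$
The $\ell$-th largest ratio is then at most $(\kappa m/\ell)^4$. Hence every set $U$ of $u\geq1$ vertices satisfies
\begin{equation}\label{eq:ratios}
\prod_{v\in U}\rho(v)\leq\left(\frac{(\kappa m)^u}{u!}\right)^{4}\leq\left(\frac{e\kappa m}{u}\right)^{4u}.
\end{equation}

\subsection{Proof of the main theorem}\label{sec:main}

The first lemma connects the vertices of high degree in a way that creates little new symmetry.

\begin{lm}[Skeleton lemma]\label{lm:skel}
Suppose that $U=U_\Delta$ has $u\geq1$ vertices, and let $\alpha_G$ be the number of permutations of $U$ induced by $\Aut(G)$. There are $u-1$ paths in $G$, with ends in $U$ and interior vertices outside $U$, that together with $U$ form a connected graph whose degrees $d(x)$ satisfy
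$$\prod_{x\in U}d(x)!\leq\alpha_G\left(\frac{8m}{u}\right)^{u}\prod_{v\in U}\rho(v)\,.$$
\end{lm}

The second lemma bounds the right-hand side in Corollary~\ref{cor:edge}. We call a component of $G-U_\Delta$ \emph{small} if it has at most $\Delta$ vertices, and \emph{large} otherwise.

\begin{lm}[Placement lemma]\label{lm:place}
Let $\Delta\geq2$ be an integer such that some edge of $G$ joins a vertex of degree greater than $\Delta$ to one of degree less than $\Delta$. Put $U=U_\Delta$ and $u=|U|$. There is a set of at most $u$ small components, called \emph{connectors}, with the following property. If $R$ is obtained from $G$ by deleting small components that are not connectors, and every vertex of $U$ has degree at least $\Delta$ in $R$, then
$$s(R,U)\leq\Delta^{6u}\left(\frac mu\right)^{8u}\prod_{v\in U}\rho(v)\,.$$
\end{lm}

The third lemma is deduced from the placement lemma and Corollary~\ref{cor:edge}.

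\begin{lm}[Ratio lemma]\label{lm:ratio}
We have $\kappa<2^{11}$.
\end{lm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\delta=m/n\geq100$, and apply Lemma~\ref{lm:skel} with $\Delta=1$, so that $U=V$. The paths are then single edges, and they form a spanning tree $T$. By Lemma~\ref{lm:stab} and \eqref{eq:ratios},
$$|\Aut(T)|\leq n\prod_{x\in V}\deg_T(x)!\leq2^n\,(8\delta)^n\,(e\kappa\delta)^{4n}\,|\Aut(G)|\,.$$
Lemma~\ref{lm:count} and \eqref{eq:trees} now give
$$2^{m-n}\leq\frac{\emb(T,G)}{|\Aut(G)|}\leq(32\delta^2)^n\,(e\kappa\delta)^{4n}\,.$$
Taking logarithms and using Lemma~\ref{lm:ratio}, we obtain $\delta\leq56+6\log\delta$. This is false for every $\delta\geq100$, so there is no bad pair.
\end{proof}

\subsection{Proofs of the three lemmas}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lm:skel}]
The set $U$ contains the root and is closed under taking parents and twins. Also, $C_v$ meets $U$ if and only if $v\in U$. For $x\in U$, let $b(x)$ be the number of children of $x$ in $U$.

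\smallskip\noindent\textbf{Symmetries of $G$.}
We claim that $\alpha_G\geq\prod_K|K|!$, where $K$ runs over the twin classes contained in $U$. For $x\in U$, let $\Lambda_x$ be the group of permutations of $U$ induced by the automorphisms of $G$ that move only vertices of $C_x\setminus\{x\}$. It permutes the nonempty sets $C_v\cap U$, where $v$ runs over the children of $x$ in $U$.

For distinct twins among these children, the maps $\theta$ and $\theta^{-1}$, extended by the identity, form an automorphism of $G$. So the image of this action contains all permutations of each twin class. The kernel contains the groups $\Lambda_v$, which have disjoint supports. Thus $|\Lambda_x|$ is at least $\prod_v|\Lambda_v|$ times the product of $|K|!$ over the twin classes of these children. The claim follows by induction up the tree.

If $b=k_1+\dots+k_t$, then $b!/\prod_\ell k_\ell!\leq\prod_\ell(b/k_\ell)^{k_\ell}$. Applying this at each $x\in U$, and using $b(x)\leq\deg x$, we get
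\begin{equation}\label{eq:multi}
\prod_{x\in U}b(x)!\leq\alpha_G\prod_{v\in U}\rho(v)\,.
\end{equation}

\smallskip\noindent\textbf{The paths.}
For each $v\in U$ other than the root, take a shortest path from $\pi(v)$ to $C_v\cap U$ inside $C_v\cup\{\pi(v)\}$. Its interior avoids $U$, and we denote its last vertex by $z(v)$. By induction up the tree, these paths connect all of $C_x\cap U$ for every $x\in U$. So they connect $U$.

Let $c(x)$ be the number of distinct last edges of the paths with $z(v)=x$. Then $d(x)\leq b(x)+c(x)$. Since $c(x)\leq\deg x$ and $\deg z(v)\leq\deg v$, we have
$$\prod_{x\in U}c(x)!\leq\prod_{x\in U}(\deg x)^{c(x)}\leq\prod_{v\in U}\deg v\leq\left(\frac{2m}u\right)^{u}.$$
Finally, $d(x)!\leq2^{b(x)+c(x)}\,b(x)!\,c(x)!$ and $\sum_x(b(x)+c(x))\leq2u$. Together with \eqref{eq:multi}, this proves the lemma.
\end{proof}

In the next proof we must count placements of $U$ without paying for the other vertices, which may be far more numerous. We do so by showing that the embeddings are automorphisms on the large components, and then estimating the order of a group one prime at a time.

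\begin{proof}[Proof of Lemma~\ref{lm:place}]
We proceed in four steps.

\smallskip\noindent\textbf{Comparison of $G$ and $H$.}
Let $f$ be an edge as in the statement. By \eqref{eq:kelly}, $G-f$ embeds in $H$. So we may assume that $V(H)=V$ and $H=G-f+f'$ for some pair $f'$. Every vertex of $U$ has degree at least $\Delta$ in $G-f$. As the degree sequences agree, $U$ is also the set of vertices of degree at least $\Delta$ in $H$, and its degree sums in $G$ and $H$ are equal. Hence $f'$, like $f$, has exactly one end in $U$, and
$$G-U=H-U\,.$$

For $X\in\{G,H\}$, let $\alpha_X$ be the number of permutations of $U$ induced by $\Aut(X)$. The automorphisms of $G$ that preserve the pairs $f$ and $f'$ are automorphisms of $H$, and they form a subgroup of index at most $m\binom n2$ in $\Aut(G)$. So $\alpha_G\leq m\binom n2\alpha_H$.

An embedding $\varphi:R\to X$ permutes $U$, because of the degrees. Let $P_X$ be the set of permutations $\varphi|_U$ that arise. The group $\Aut(X)$ acts on $P_X$ by composition. Each orbit has $\alpha_X$ elements and yields one isomorphism type of marked graph. Therefore
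\begin{equation}\label{eq:sP}
s(R,U)\leq\frac{|P_G|}{\alpha_G}+\frac{|P_H|}{\alpha_H}\leq\frac{m^3}{\alpha_G}\max_X|P_X|\,.
\end{equation}

\smallskip\noindent\textbf{Reduction to a group.}
Let $L$ be the graph formed by the large components. It is contained in $R$. An embedding $\varphi:R\to X$ maps $R-U$ into $X-U=G-U$, so it maps $L$ into $L$. By counting vertices and edges, it restricts to an automorphism of $L$. Consequently, it maps each small component in $R$ into a small component.

Take the paths of Lemma~\ref{lm:skel}. The interior of each is empty or lies in one component of $G-U$. The connectors are the small components that contain an interior vertex of some path. Define a set $B$ of at most $3u$ pairs of vertices of $R$ as follows. For each path, include its first and last edges. If its interior lies in a connector and has at least two vertices, include also the pair formed by its first and last interior vertices.

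Let $S$ be the graph consisting of the vertices of $U$, the pairs in $B$ with their ends, and all large components that meet a pair in $B$. Then $S$ is connected. A vertex $x\in U$ has degree $d(x)$ in $S$, and every other vertex has degree less than $2\Delta$. Let $\Gamma$ be the group of automorphisms of $S$ that preserve $U$, and let $\gamma$ be the number of permutations of $U$ that it induces.

Every pair in $\varphi(B)$ is an edge of $X$ or lies in a small component. There are at most $m+n\Delta/2\leq\Delta m$ such pairs, so the number of possible sets $\varphi(B)$ is at most
$$\sum_{k\leq3u}\binom{\Delta m}{k}\leq\left(\frac{e\Delta m}{3u}\right)^{3u}\leq\left(\frac{\Delta m}u\right)^{3u}.$$
As $\varphi$ permutes $U$ and is an automorphism on $L$, the set $\varphi(B)$ determines the graph $\varphi(S)$. So if $\varphi(B)=\varphi'(B)$, then $\varphi^{-1}\varphi'$ is defined on $S$ and belongs to $\Gamma$. It follows that
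\begin{equation}\label{eq:PX}
|P_X|\leq\left(\frac{\Delta m}u\right)^{3u}\gamma\,.
\end{equation}

\smallskip\noindent\textbf{The order of the group.}
Let $\gamma_0$ be the number of permutations of $U$ induced by the stabilizer of the root in $\Gamma$, so that $\gamma\leq u\gamma_0$. Write $\gamma_0=\gamma_1\gamma_2$, where $\gamma_1$ collects the prime factors less than $2\Delta$ and $\gamma_2$ collects the others.

By Lemma~\ref{lm:stab}, $\gamma_0$ divides $\prod_{x\in V(S)}\deg_S(x)!$. The vertices outside $U$ contribute only primes less than $2\Delta$ to this product, so $\gamma_2\leq\prod_{x\in U}d(x)!$.

On the other hand, $\gamma_1$ divides $u!$, in which a prime $p$ has exponent at most $u/(p-1)$. Put $k=2\Delta-1$. For a prime $p\leq k$ we have $k\leq(2p-1)\lfloor k/p\rfloor\leq3(p-1)\lfloor k/p\rfloor$. Hence
$$\gamma_1\leq\prod_{p\leq k}p^{u/(p-1)}\leq\Big(\prod_{p\leq k}p^{\lfloor k/p\rfloor}\Big)^{3u/k}\leq(k!)^{3u/k}\leq\Delta^{3u}\,,$$
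where the last step is the inequality of arithmetic and geometric means.

\smallskip\noindent\textbf{Conclusion.}
Combining these bounds with \eqref{eq:sP}, \eqref{eq:PX} and Lemma~\ref{lm:skel} gives
$$s(R,U)\leq m^3\cdot u\,8^u\cdot\Delta^{6u}\left(\frac mu\right)^{4u}\prod_{v\in U}\rho(v)\,.$$
Since $m/u\geq100$, both $m$ and $u\,8^u$ are at most $(m/u)^u$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:ratio}]
For an integer $a\geq0$, put $\eta_a=2^a|U_{2^a}|/(4m)$. The powers of two up to $\deg v$ add up to at most $2\deg v$, so
\begin{equation}\label{eq:eta}
\sum_{a\geq0}\eta_a\leq1\,.
\end{equation}

Fix an integer $j\geq1$ and put $q=2^j$. We estimate $N(q^2)$. At most $2m/q$ vertices have degree at least $q$. If $\rho(v)\geq q^2$ and $\deg v<q$, then $C_v$ is a component of $G-U_q$ with last vertex $v$. These components are disjoint, so at most $n/q\leq m/q$ of them have more than $q$ vertices. Thus
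\begin{equation}\label{eq:N}
N(q^2)\leq\frac{3m}q+\sum_{i\geq0}|W_i|\,,
\end{equation}
where $W_i$ is the set of vertices $v$ with
$$\rho(v)\geq q^2,\qquad\deg v<q,\qquad|C_v|\leq q,\qquad2^i\leq\mu(v)<2^{i+1}\,.$$

\smallskip\noindent\textbf{A single scale.}
Suppose that $W_i$ is nonempty. Put $a=i+j$, $\Delta=2^a$, $U=U_\Delta$ and $u=|U|$. For $v\in W_i$, the vertices of $C_v$ have degree less than $\Delta$, and their neighbors outside $C_v$ have degree at least $\rho(v)\mu(v)\geq q\Delta$. So $C_v$ is a small component of $G-U$, and Lemma~\ref{lm:place} applies to $\Delta$.

Reserve $\Delta$ edges at each vertex of $U_{q\Delta}$. Form $R$ by deleting from $G$ every $C_v$, with $v\in W_i$, that is not a connector and meets no reserved edge. The vertices of $U\setminus U_{q\Delta}$ lose no edges, so every vertex of $U$ has degree at least $\Delta$ in $R$. If $k$ components are deleted, then
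\begin{equation}\label{eq:Wi}
|W_i|\leq k+u+\Delta|U_{q\Delta}|\leq k+\frac{4m}q(\eta_a+\eta_{a+j})\,.
\end{equation}

If two deleted components $C_v$ and $C_{v'}$ are equivalent, they have the same neighbors in $U$. Then $v$ and $v'$ have the same parent, and they are twins. So the equivalence classes have sizes $k_\ell\leq2^{i+1}-1$. By concavity, $\log(k_\ell+1)\geq k_\ell\,(i+1)/2^{i+1}$. Corollary~\ref{cor:edge} therefore gives
\begin{equation}\label{eq:k}
k\leq\frac{2^{i+2}}{i+1}\log s(R,U)\,.
\end{equation}

By Lemma~\ref{lm:place}, \eqref{eq:ratios} and $e^4<m/u$, we have
$$\log s(R,U)\leq u\left(4\log\kappa+6a+13\log\frac mu\right).$$
Here $u=4m\eta_a/2^a$, and $\log(m/u)\leq a+\log(1/\eta_a)$. The inequality $\log t\leq t$, with $t=2^{-a}/\eta_a$, gives $\eta_a\log(1/\eta_a)\leq a\eta_a+2^{-a}$. Hence
$$\log s(R,U)\leq\frac{4m}{2^a}\Big(\eta_a(4\log\kappa+32a)+13\cdot2^{-a}\Big)\,.$$
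We substitute this in \eqref{eq:k} and use $a=i+j\leq j(i+1)$, which yields
\begin{equation}\label{eq:kfinal}
k\leq\frac{16m}q\Big(\eta_a(4\log\kappa+32j)+13\cdot2^{-a}\Big)\,.
\end{equation}

\smallskip\noindent\textbf{All scales.}
Sum \eqref{eq:Wi} and \eqref{eq:kfinal} over $i$, using \eqref{eq:eta} and $\sum_{a\geq j}2^{-a}\leq1$. With \eqref{eq:N}, we obtain
$$N(4^j)\leq\frac m{2^j}\big(3+8+64\log\kappa+512j+208\big)\leq\frac m{2^j}\big(64\log\kappa+731j\big)\,.$$
Note that $j\,2^{(1-j)/2}\leq3/2$ for every integer $j\geq1$. So for $4^j\leq t<4^{j+1}$ we have
$$\frac{N(t)\,t^{1/4}}m\leq2^{(1-j)/2}\big(64\log\kappa+731j\big)\leq64\log\kappa+1100\,.$$
For $1\leq t<4$, the left-hand side is at most $\sqrt2\,n/m<1$. The minimality of $\kappa$ now gives $\kappa\leq64\log\kappa+1100$, and this fails for every $\kappa\geq2^{11}$.
\end{proof}

\end{document}
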